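# Quantum Boltzmann fluctuations near a Bose–Einstein condensate on polynomial time scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Hott derived the cubic quantum Boltzmann collision term for the fluctuations around a condensate of density $N$, for times and volumes bounded by powers of $\log N$. In their model and scaling, we prove it up to times $N^{1-\varepsilon}$, in boxes as large as any power of $N$. We also obtain an expansion to all orders, and we treat a small fixed coupling, where the Beliaev–Landau collision operator appears. In a fixed box the time exponent is optimal. The main new tool is an a priori bound for the Husimi measure of the interacting state.

## 1. Setting and results

### 1.1 The model

Consider bosons on a three-dimensional torus of side $L$, with momenta in $\Lambda^*=(2\pi/L)\mathbb Z^3$ and $[a_p,a_q^*]=\delta_{pq}$. Let $\mathcal N$ be the number operator, let $E(p)=|p|^2/2$, and let $\hat v\ge0$ be a radial Schwartz function. The Hamiltonian is
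$$H=\sum_pE(p)a_p^*a_p+H_4-\lambda\hat v(0)\mathcal N,\qquad H_4=\frac{\lambda}{2NL^3}\sum_{k,p,q}\hat v(k)a^*_{p+k}a^*_{q-k}a_qa_p .$$
The paper [1] assumes $\hat v(0)=0$. Otherwise, the last term of $H$ removes the rotation of the condensate phase.

Let $W$ be the Weyl operator with $W^*a_pW=a_p+\sqrt{NL^3}\,\delta_{p0}$, and put $g=\lambda/\sqrt N$. Then $W^*HW=\text{const}+H_2+H_3+H_4$, where
$$H_2=\sum_p\Big[(E+\lambda\hat v)a_p^*a_p+\frac{\lambda\hat v}2(a_pa_{-p}+a_p^*a_{-p}^*)\Big],$$
$$H_3=\frac g{L^{3/2}}\sum_{k,q}\hat v(k)\,a^*_{q+k}(a_k+a^*_{-k})a_q .$$
Write $O(s)=e^{isH_2}Oe^{-isH_2}$ and $\Omega=\sqrt{E(E+2\lambda\hat v)}$. Then
$$a_p(s)=\Big(\cos s\Omega-i(E+\lambda\hat v)\frac{\sin s\Omega}{\Omega}\Big)a_p-i\lambda\hat v\,\frac{\sin s\Omega}\Omega\,a^*_{-p}.\tag{1}$$

**Initial data.** Define operators $c_p$ by $a_p=u_pc_p-w_pc^*_{-p}$, where $w$ is a real, even Schwartz function and $u=\sqrt{1+w^2}$. For a Schwartz function $f\ge0$, let $\omega=\operatorname{Tr}(\rho_0\,\cdot)$ be the centered quasifree state with
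$$\omega(c_p^*c_q)=\delta_{pq}f(p),\qquad\omega(c_pc_q)=0.$$
The gas starts in the state $W\rho_0W^*$. Two cases are of special interest.

- *Particle data:* $w=0$. These are the data of [1].
- *Quasiparticle data,* for $\hat v(0)=0$: $w=(\gamma^{-1}-\gamma)/2$, where $\gamma=(1+2\lambda\hat v/E)^{-1/4}$. Here $\hat v/E$ is a Schwartz function. We call the corresponding operators $b_p$. They satisfy $b_p(s)=e^{-is\Omega(p)}b_p$.

**Observables.** As in [1], we remove the condensate and the quadratic flow. Set
$$U_t=e^{itH_2}e^{-it(H_2+H_3+H_4)},\qquad\langle X\rangle_t=\omega(U_t^*XU_t).$$
The generator of $U_t$ is $V(t)=H_3(t)+H_4(t)$. For a function $J$ with $|J|\le1$, let
$$X_\Psi=L^{-3/2}c_0,\qquad X_F=L^{-3}\sum_pJ(p)c_p^*c_p,\qquad X_G=L^{-3}\sum_pJ(p)c_pc_{-p}.$$
For $X_G$ we also assume $L^{-3}\sum|J|^2\le1$. The condensate correction and the centered momentum distribution are
$$\Psi_t=\langle X_\Psi\rangle_t,\qquad F_t[J]=L^{-3}\sum_pJ(p)F_t(p)=\langle X_F\rangle_t-J(0)|\Psi_t|^2 .$$
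For particle data these are the quantities of [1], indexed by microscopic time.

### 1.2 Previous results

Chen and Hott [1] take $t=T\lambda^{-2}$ and identify $F_t-F_0$ as a Boltzmann term, up to an error $o(1/N)$. They reach $t\sim(\log N/\log\log N)^2$ for fixed $L$. For the continuum collision operator they reach $t\sim(\log N/\log\log N)^{2/7-}$.

Their sequel [2] allows $\hat v(0)>0$ and uses a renormalized Hartree–Fock–Bogoliubov flow. Its error is $e^{cL^3\lambda t}N^{-3/2}$, which gives $t\sim(\log N)^2$ for fixed $L$. To my knowledge these are the best results on this problem.

Related results with longer times or larger volumes do not give this collision term.

- Benedikter, Boccato and Morellini [3] prove a Bogoliubov norm approximation with error $tN^{-1/2}$, for finitely many excitations on a fixed torus.
- Nam, Rademacher and Soffer [4] prove long-time Bogoliubov approximation for a dispersing condensate in $\mathbb R^3$.
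- Ferretti [5] proves Hartree approximation at fixed times in an iterated thermodynamic limit.
- Madsen, Nam, Spohn and Tran [6] reach the kinetic time for equilibrium time correlations of lattice fermions.

### 1.3 New results

Fix $A\ge1$ and $0<\varepsilon<1/2$. Put $\chi=1$ if $\hat v(0)=0$, and $\chi=(1+\lambda t)^2$ otherwise. In Theorems 1–3 we assume
$$N\ge2,\quad N^{-A}\le\lambda\le1,\quad1\le L\le N^A,\quad t\ge1,\quad\alpha:=g\chi t\le N^{-\varepsilon}.\tag{2}$$
Constants may depend on $\hat v,f,A,\varepsilon$, on Schwartz bounds for $w$, and on fixed auxiliary parameters such as $n$ and $\eta$. They never depend on $N,\lambda,L,t$. Throughout, $\lambda_0>0$ is a small constant depending only on $\hat v$.

The Duhamel terms are
$$D_n(X)=\int_{t\ge s_1\ge\dots\ge s_n\ge0}i^n\,\omega\big([V(s_n),\dots[V(s_1),X]\dots]\big)\,ds .$$

**Theorem 1 (all orders).** *For $X\in\{X_\Psi,X_F,X_G\}$, $n\ge0$ and $\eta>0$,*
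$$|D_n(X)|+\Big|\langle X\rangle_t-\sum_{j<n}D_j(X)\Big|\le CN^\eta\alpha^n .$$
*The same right side bounds these quantities at all times in $[0,t]$.*

Write $p_3=p_1+p_2$, $f_j=f(p_j)$ and $f_{-3}=f(-p_3)$, and likewise for other functions. Put
$$\mathcal C(f)=(1+f_1)(1+f_2)f_3-f_1f_2(1+f_3),$$
$$\mathcal C'(f)=(1+f_1)(1+f_2)(1+f_{-3})-f_1f_2f_{-3}.$$
Wick ordering with respect to $\omega$ gives $\int_0^tH_3(s)\,ds=B+B_1$. Here $B_1$ is linear in $c_0,c_0^*$, and
$$B=\frac g{L^{3/2}}\sum_{p_1,p_2}\Big(\frac\beta2\,{:}c^*_{p_3}c_{p_1}c_{p_2}{:}+\frac{\beta'}6\,c_{-p_3}c_{p_1}c_{p_2}\Big)+\text{h.c.}$$
The coefficients $\beta,\beta'$ are symmetrized over the annihilation operators and can be read off from (1). The finite-time Boltzmann term is
$$\mathcal B_t[J]=\frac{g^2}{L^6}\sum_{p_1,p_2}\Big[\frac{|\beta|^2}2(J_1+J_2-J_3)\,\mathcal C(f)+\frac{|\beta'|^2}6(J_1+J_2+J_{-3})\,\mathcal C'(f)\Big].\tag{3}$$
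The discrete collision operators of [1, Theorem 2.1] come from expanding this term in $\lambda$.

**Theorem 2 (any box).** *For every $\eta>0$,*
$$\big|F_t[J]-F_0[J]-\mathcal B_t[J]\big|\le CN^\eta\,\alpha^2\Big(\alpha^2+\frac{\chi^2}N\Big)\Theta$$
*with $\Theta=1$. The same bound holds for $\langle X_G\rangle_t-D_1(X_G)-D_2(X_G)$.*

*If $\hat v(0)=0$ and $\lambda\le\lambda_0$, the bound for $F$ also holds with $\Theta=t^{-1}+L^{-1}+\kappa^2$. Here $\kappa=\lambda$ for particle data and $\kappa=0$ for quasiparticle data.*

For $\hat v(0)=0$, let $\Phi=\Omega_1+\Omega_2-\Omega_3$. Using the quasiparticle coefficients $u,w,\gamma$, define
$$\mathcal M=\hat v_1\gamma_1(u_2u_3+w_2w_3)+\hat v_2\gamma_2(u_1u_3+w_1w_3)-\hat v_3\gamma_3(u_1w_2+w_1u_2),$$
$$Q_\lambda[J]=\frac\pi{(2\pi)^6}\int_{\mathbb R^6}\delta(\Phi)\,\mathcal M^2\,(J_1+J_2-J_3)\,\mathcal C(f)\,dp_1dp_2 .$$
This is the collision operator of Beliaev and Landau damping; see [7] for background. At $\lambda=0$ it is the operator $Q$ of [1, Theorem 2.2].

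**Theorem 3 (continuum operator).** *Let $\hat v(0)=0$, $\lambda\le\lambda_0$ and $L\ge t^{1+\varepsilon}$. Fix a smooth $J$ with bounded derivatives.*

*(a) For particle data and $t=T\lambda^{-2}$ with $T$ fixed,*
$$F_t[J]-F_0[J]=\frac TN\Big(Q_0[J]+O(\lambda+N^{-\varepsilon})\Big),$$
$$\Psi_t=-\frac{iT}{\lambda\sqrt N}\Big(\int\frac{\hat vf\,dp}{(2\pi)^3}+O(\lambda+N^{-\varepsilon/2})\Big).$$
*Moreover, $F$ obeys the closed equation*
$$\begin{aligned}F_t[J]-F_0[J]={}&\frac{g^2}{L^6}\int_0^t\sum_{p_1,p_2}\frac{\sin((t-s)\Phi)}\Phi(\hat v_1+\hat v_2)^2(J_1+J_2-J_3)\,\mathcal C(F_s)\,ds\\&+O\Big(\frac{\lambda+N^{-\varepsilon}}N\Big).\end{aligned}$$

*(b) For quasiparticle data,*
$$F_t[J]-F_0[J]=\frac{\lambda^2t}N\Big(Q_\lambda[J]+O(t^{-1}+N^{-\varepsilon})\Big).$$

In (a), condition (2) allows $t$ up to $N^{1-2\varepsilon}/T$. In (b), the coupling may be independent of $N$, and then $t$ may be of order $N^{1/2-\varepsilon}$.

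**Proposition 4 (sharpness in a fixed box).** *For $L=2\pi$ there are $\hat v$ with $\hat v(0)=0$, particle data, and a test function $J$ such that*
$$\mathcal B_t[J]\ge c(gt)^2\qquad\text{and}\qquad|F_t[J]-F_0[J]|\le C$$
*for all $N\ge2$, $t\ge0$ and $\lambda\le\lambda_0$. Thus the Boltzmann approximation fails when $gt\to\infty$. For $t=T\lambda^{-2}$, this means $t/N\to\infty$.*

In the scaling $t=T\lambda^{-2}$, the time ranges compare as follows.

| Setting | Previously | Expansion valid up to | Boltzmann term with error $o(1/N)$ up to |
|---|---|---|---|
| $\hat v(0)=0$, continuum | $(\log N/\log\log N)^{2/7-}$ [1] | $N^{1-}$ | $N^{1-}$ |
| $\hat v(0)=0$, fixed $L$ | $(\log N/\log\log N)^2$ [1] | $N^{1-}$ | $N^{1/2-}$ |
| $\hat v(0)>0$ | $(\log N)^2$, fixed $L$ [2] | $N^{1/3-}$ | $N^{1/6-}$ |

**Limitations.** We assume Schwartz data, whereas [1] needs only finite regularity and decay. In the last row we expand around the flow of $H_2$, not the renormalized flow of [2]. We do not reach $L=\infty$, or the time $N/\lambda^2$ at which $F$ should change by order one.

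**Method and credit.** The Duhamel scheme is that of [1]. There the remainder is bounded by moments of $\mathcal N$. Those bounds grow exponentially in time and cost a power of the volume at each order.

We replace them by connected tensor networks in the field, which cost the volume only once. Every large network is bounded by a product of networks of bounded size, so the hierarchy closes and a single Gronwall estimate suffices. Controlling a flow by finitely many multilinear expressions is an idea from classical wave kinetic theory [8, 9]. We also use Berezin's anti-Wick calculus [10] and the usual spanning-tree counting of Feynman graphs, as in [11].

## 2. A momentum cutoff

Fix $0<\theta\le\varepsilon/30$. Put $R=N^\theta$ and $\Lambda_R^*=\{p\in\Lambda^*:|p|\le R\}$. A quantity is *negligible* if it is $O(N^{-k})$ for every $k$. By (2), $t\le N^{A+1}$ and $\alpha\ge N^{-A-1}$, so negligible terms can be absorbed into all our errors. All time variables lie in $[0,t]$.

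Delete from $H_3$, $H_4$ and $X$ every monomial containing a mode $|p|>R$, and leave $H_2$ unchanged. A tilde marks the resulting objects, such as $\tilde V$, $\tilde U_s$ and $\tilde D_n$.

The unitary $\tilde U_s$ acts only on the modes in $\Lambda_R^*$. On these modes, $H_2+\tilde H_3+\tilde H_4$ is, up to a constant, the Weyl conjugate of a number-conserving Hamiltonian. Hence the cut-off dynamics is well defined.

We regard Hilbert–Schmidt operators as vectors on which observables act from the left, and put $\psi_0=\rho_0^{1/2}$. Let $\Pi_r$ project onto states with no particle of momentum greater than $r$. A family of vectors $\psi$ is

- *tame* if $\|(\mathcal N+1)^k\psi\|\le C_kN^{C_k}$ for every $k$;
- *$r$-local* if it is tame and $\|(1-\Pi_r)\psi\|$ is negligible.

By Cauchy–Schwarz, a tame negligible vector remains negligible after multiplication by any power of $\mathcal N$.

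**Lemma 5.** *Let $r=cR$, with $c\in(0,1]$ fixed.*

1. *The operators $e^{\pm isH_2}$, $U_s$, $\tilde U_s$, $V(s)$, $\tilde V(s)$ and $X$ preserve tameness.*
2. *The vector $\psi_0$ is $r$-local. Both $V(s)$ and $\tilde V(s)$ map $r$-local vectors to $2r$-local vectors. If $\psi$ is $R/2$-local, then $(V(s)-\tilde V(s))\psi$ is negligible.*
3. *For each fixed $n$, the difference $D_n(X)-\tilde D_n(\tilde X)$ is negligible. This holds separately for each choice of cubic and quartic factors.*

*Proof.* (1) The $k$-th summands of $H_3$, $H_4$ and their cut-off versions are bounded relative to $C\hat v(k)(\mathcal N+1)^2$. They change the particle number by at most one.

Similarly, $X$, $W^*\mathcal NW$, $W\mathcal NW^*$ and, by (1), $\mathcal N(\pm s)$ are bounded relative to $N^C(\mathcal N+1)$. They change the particle number by at most two. Taking powers shows that $W^{\pm1}$ and $e^{\pm isH_2}$ preserve tameness. Number conservation then gives the same for $U_s$ and $\tilde U_s$. These bounds also justify the Duhamel formulas below.

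(2) Wick's theorem shows that $\psi_0$ is tame. Let $\mathcal N_{>r}=\sum_{|p|>r}a_p^*a_p$. Then $\omega(\mathcal N_{>r})$ is negligible, since $f$ and $w$ are Schwartz and $L\le N^A$. Thus $\psi_0$ is $r$-local.

For $r\ge1$, formula (1) gives
$$\mathcal N_{>r}(\pm s)\le C\mathcal N_{>r}+C\sum_{|p|>r}\hat v(p)^2 .$$
So $e^{\pm isH_2}$ preserves $r$-locality. In $H_3+H_4$, the summands with $|k|>r$ are negligible on tame vectors. The other summands map $\operatorname{Ran}\Pi_r$ into $\operatorname{Ran}\Pi_{2r}$. If $2r\le R$, they agree on $\operatorname{Ran}\Pi_r$ with their cut-off versions.

(3) Expand the commutators into matrix elements $\langle V\cdots V\psi_0,XV\cdots V\psi_0\rangle$. Apply (2), starting from $r=2^{-n-1}R$. Matrix elements of $X-\tilde X$ between $R$-local vectors are negligible, because the vacuum expectation of $X-\tilde X$ is a tail sum of $Jw^2$ or $Juw$. ∎

## 3. Counting graphs

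Let $I=\Lambda_R^*\times\{\pm\}$. An index $i=(p,\sigma)$ has momentum $p$, sign $\sigma$ and conjugate $\bar i=(-p,-\sigma)$. Write $\mathsf a_{(p,-)}=a_p$ and $\mathsf a_{(p,+)}=a^*_{-p}$.

A *kernel* of degree $d\in\{1,2,3,4\}$ is a function $K$ on $I^d$ such that $|K|\le L^{3-3d/2}$, and $K$ vanishes unless the momenta sum to zero. It defines the polynomial $\sum K(i_1,\dots,i_d)\mathsf a_{i_1}\cdots\mathsf a_{i_d}$.

The coefficients in (1) are $O(\sqrt\chi)$. Those of
$$a_k(s)+a_{-k}^*(s)=\cos(s\Omega)(a_k+a^*_{-k})-i\tfrac E\Omega\sin(s\Omega)(a_k-a_{-k}^*)$$
are $O(1)$. Hence $\tilde H_3(s)$, $\tilde H_4(s)$ and $\tilde X$ are kernel polynomials multiplied by
$$Cg\chi,\qquad Cg\chi\cdot\chi N^{-1/2},\qquad CL^{-3},$$
respectively. Note that (2) implies $\chi\le4N^{1/3}$.

Consider a multigraph with $n$ vertices of degree at most four, $e$ edges and $c$ components. A *flow* assigns opposite momenta to the two ends of each edge, with zero sum at each vertex. It is determined by its values on the $e-n+c\le2n$ edges outside a spanning forest. The kernel normalizations multiply to $L^{3n-3e}$, and therefore
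$$L^{3n-3e}\cdot\#\{\text{flows bounded by }2R\}\le C_nL^{3c}R^{6n}.\tag{4}$$

Now expand $\tilde D_n(\tilde X)$ by Wick's theorem. Vertex $0$ is $\tilde X$, and vertex $j$ is a monomial of $\tilde V(s_j)$. The $j$-th commutator places vertex $j$ either to the left or to the right of all vertices with smaller index.

Let $E_j$ be the set of edges from $j$ to vertices of smaller index. For a fixed pairing, the sum over placements is the product of the self-contractions and of the factors
$$\prod_{e\in E_j}C_e^{\rm left}-\prod_{e\in E_j}C_e^{\rm right},\qquad j=1,\dots,n.\tag{5}$$
Here $C_e^{\rm left}$ and $C_e^{\rm right}$ are the two orderings of the contraction. They are bounded and conserve momentum.

The factor (5) vanishes if $E_j=\emptyset$, so only connected graphs contribute. By (4), a graph with $n_4$ quartic vertices contributes at most
$$C_nR^{6(n+1)}\,\alpha^n\,(\chi/\sqrt N)^{n_4}.\tag{6}$$

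## 4. The a priori bound

### 4.1 The Husimi measure

For $z\in\mathbb C^{\Lambda_R^*}$, let $|z\rangle$ be the normalized coherent state. Define
$$\operatorname{Op}(P)=\int P(z)\,|z\rangle\langle z|\prod_p\frac{d^2z_p}\pi .$$
The Husimi measure of the cut-off evolution is the probability measure $\mu_s$ given by
$$\int P\,d\mu_s=\omega\big(\tilde U_s^*\operatorname{Op}(P)\tilde U_s\big).$$
Put $\zeta_{(p,-)}=z_p$, $\zeta_{(p,+)}=\bar z_{-p}$ and $\partial_i=\partial/\partial\zeta_i$, so that $\overline{\zeta_i}=\zeta_{\bar i}$. The measure $\mu_0$ is a centered Gaussian whose covariance is bounded and conserves momentum. By Lemma 5, each fixed moment of $\mu_s$ is bounded by a power of $N$.

On polynomials, $\operatorname{Op}$ is anti-normal ordering. Let $\tilde V(s)=\operatorname{Op}(h_s)$. Each contraction arising in the reordering lowers the degree by two and sums over $O(R^3L^3)$ indices. It therefore turns a kernel into $O(R^3)$ times a kernel, or into an irrelevant constant.

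We use the identities
$$a_p\operatorname{Op}(P)=\operatorname{Op}(z_pP),\qquad a_p^*\operatorname{Op}(P)=\operatorname{Op}(\bar z_pP-\partial_{z_p}P)$$
and their adjoints. For smooth $P$ with polynomially bounded derivatives, they give
$$\frac d{ds}\int P\,d\mu_s=\int\mathcal L_sP\,d\mu_s,\qquad\mathcal L_sP=i\sum_{1\le|\nu|\le4}\frac{(-1)^{|\nu|}}{\nu!}\big(\partial_{\bar z}^\nu h_s\,\partial_z^\nu P-\partial_z^\nu h_s\,\partial_{\bar z}^\nu P\big).$$
Thus $\mathcal L_s$ is $Cg\chi R^3$ times a sum, over $1\le r\le d\le4$, of operators
$$\mathcal L_{K,r}=\sum_{i_1,\dots,i_d}K(i_1,\dots,i_d)\,\zeta_{i_{r+1}}\cdots\zeta_{i_d}\,\partial_{\bar i_1}\cdots\partial_{\bar i_r}.$$
The kernels $K=K_{s,d,r}$ are Lipschitz in $s$, with constant at most $N^C$.

We now choose a finite family $\mathcal K$ of kernels. It consists of:

- all kernels with exactly one nonzero entry, equal to $L^{3-3d/2}$;
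- the kernels $K_{s,d,r}$ for $s$ in a grid of mesh $N^{-C'}$ in $[0,t]$;
- the adjoints $K^\dagger(i_1,\dots,i_d)=\overline{K(\bar i_1,\dots,\bar i_d)}$ of these.

Take $C'$ large. Then $K_{s,d,r}$ differs from its value at the nearest grid point by a combination of single-entry kernels whose coefficients have $\ell^1$ norm at most one. Consequently
$$\#\mathcal K\le N^C,\qquad\mathcal L_s=\sum_{K\in\mathcal K,\ r}\varrho_{K,r}(s)\,\mathcal L_{K,r},\qquad\sum_{K,r}|\varrho_{K,r}(s)|\le Cg\chi R^3.\tag{7}$$

### 4.2 Networks

A *network* $\Gamma$ is a connected multigraph, possibly with loops and free legs, in which each vertex carries a kernel from $\mathcal K$ and has one leg for each argument of that kernel. Its *size* $n(\Gamma)$ is the number of vertices. Its value is the polynomial
$$\Gamma(z)=\sum\ \prod_{\text{vertices}}K(i_1,\dots,i_d)\prod_{\text{free legs}}\zeta_i .$$
The sum runs over all assignments of indices to legs in which the two ends of each edge carry conjugate indices. Replacing every kernel by its adjoint gives a network with value $\overline{\Gamma(z)}$.

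A derivative $\partial_{\bar i}$ selects a free leg and fixes its index to be $\bar i$. This gives the following rule.

**Gluing rule.** Suppose the $r$ derivatives of $\mathcal L_{K,r}$ fall on networks $\Gamma_1,\dots,\Gamma_k$, each receiving at least one. After summation against $K$, the result is a sum of networks of size $1+\sum_bn(\Gamma_b)$. The number of terms is bounded in terms of the sizes alone.

Fix an integer $\ell\ge3A/\theta$, so that $L^{3/\ell}\le R$. Let $\mathcal G$ be the set of networks with $\ell\le n(\Gamma)\le8\ell$. By (7), $\#\mathcal G\le N^{C_1}$ for some constant $C_1$. Define
$$Y(z)=\max\Big(1,\ \max_{\Gamma\in\mathcal G}|\Gamma(z)|^{1/n(\Gamma)}\Big).$$

**Lemma 6.** *Every network with $n(\Gamma)\ge\ell$ satisfies $|\Gamma(z)|\le Y(z)^{n(\Gamma)}$.*

*Proof.* We may assume $n(\Gamma)>8\ell$. Root a spanning tree at a vertex of tree degree one, so that every vertex has at most three children.

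While more than $4\ell$ vertices remain, remove a minimal subtree of descendants that has at least $\ell$ vertices. By minimality, it has at most $3\ell$ vertices. This partitions the vertices into at least two connected pieces $P$, each of size between $\ell$ and $4\ell$.

Sum over the free legs and all internal edges of a piece $P$. The result is a tensor $T_P$, indexed by the edges leaving $P$. By Cauchy–Schwarz, contracting two tensors along all their common edges gives a tensor whose $\ell^2$ norm is at most the product of their norms. Repeating this gives
$$|\Gamma(z)|\le\prod_P\|T_P\|_2 .$$
Now $\|T_P\|_2^2$ is the value of the graph obtained by joining $P$ to its adjoint along the cut edges. This graph is connected and has size $2n(P)\in[2\ell,8\ell]$, so it belongs to $\mathcal G$. Hence $\|T_P\|_2\le Y^{n(P)}$. ∎

**Proposition 7.** *The quantity $\sup_{s\le t}\mu_s(Y>R^8)$ is negligible.*

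*Proof.* Let $m$ be a multiple of $(8\ell)!$, so large that $m\ge16\ell$ and $(\#\mathcal G)^{16\ell/m}\le R$. Set
$$Z=1+\sum_{\Gamma\in\mathcal G}|\Gamma|^{2m/n(\Gamma)},\qquad y=Z^{1/2m}\ge Y,\qquad x=R^{-16m}Z .$$
Each summand of $Z$ is a monomial in $\Gamma$ and $\bar\Gamma$. Choose a smooth $\varphi$ with $x\le\varphi(x)\le2x$ on $[0,1]$ and $\varphi=1$ on $[1,\infty)$. Put $\Upsilon=\varphi(x)$. Then $\Upsilon\ge0$, and $\Upsilon=1$ wherever $Y>R^8$.

*Initial value.* The function $|\Gamma|^{2m/n(\Gamma)}$ is a product of at most $2m/\ell$ networks, with $2m$ vertices in total. By Wick's theorem and (4), its $\mu_0$-integral is at most $CL^{6m/\ell}R^{12m}\le CR^{14m}$. Thus
$$\int\Upsilon\,d\mu_0\le C_mN^{C_1}R^{-2m}.\tag{8}$$

*Growth.* Apply the chain rule to $\mathcal L_{K,r}\Upsilon$. Each term contains $\varphi^{(q)}(x)R^{-16mq}$ and $q$ differentiated factors of $Z$, where $1\le q\le4$.

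Each differentiated factor of $Z$ is a sum over $\Gamma\in\mathcal G$ and $1\le k\le4$. Its terms consist of $k$ differentiated copies of $\Gamma$ or $\bar\Gamma$, multiplied by a monomial of degree $2m/n(\Gamma)-k$ in $\Gamma,\bar\Gamma$.

By the gluing rule, summation against $K$ joins all the differentiated copies into networks. Lemma 6 bounds each of these by $y$ raised to its size. Therefore
$$|\mathcal L_{K,r}\Upsilon|\le C_m\,y\sum_{q=1}^4|\varphi^{(q)}(x)|\,(R^{-16m}S)^q,\qquad S=\sum_{k=1}^4\sum_{\Gamma\in\mathcal G}|\Gamma|^{2m/n(\Gamma)-k}\,y^{kn(\Gamma)}.$$
The numbers $\xi_\Gamma=|\Gamma|^{2m/n(\Gamma)}/Z$ have sum at most one. Hölder's inequality gives
$$S=Z\sum_{k,\Gamma}\xi_\Gamma^{\,1-kn(\Gamma)/2m}\le4Z\,(\#\mathcal G)^{16\ell/m}\le4RZ .$$
On the support of $\varphi^{(q)}$ we have $x\le1$. There $y\le R^8$ and $x^q\le x\le\Upsilon$. Hence $|\mathcal L_{K,r}\Upsilon|\le C_mR^{12}\Upsilon$ on the whole phase space. By (7),
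$$|\mathcal L_s\Upsilon|\le C_m\,g\chi R^{15}\,\Upsilon .$$
Since $g\chi tR^{15}\le N^{-\varepsilon/2}$, Gronwall's inequality and (8) give
$$\mu_s(Y>R^8)\le\int\Upsilon\,d\mu_s\le C_m'N^{C_1-2m\theta}.$$
The constant $C_1$ does not depend on $m$, and $m$ can be arbitrarily large. ∎

## 5. Proof of Theorem 1

**The cut-off remainder.** The anti-normal symbol $P$ of $\tilde X$ is a constant plus a combination of one-vertex networks with single-entry kernels. The coefficients have $\ell^1$ norm at most $N^C$.

By (7) and the gluing rule, $\mathcal L_{s_n}\cdots\mathcal L_{s_1}P$ is a combination of networks of size $n+1$. Its coefficients have $\ell^1$ norm at most $C_nN^C(g\chi R^3)^n$.

Let $n\ge\ell$. For each of these networks, Lemma 6, Proposition 7 and the polynomial moment bounds give
$$\int|\Gamma|\,d\mu_s\le R^{8(n+1)}+\mu_s(Y>R^8)^{1/2}\,\|\Gamma\|_{L^2(\mu_s)}\le C_nR^{8(n+1)}.$$
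The Duhamel remainder is the time integral of $\int\mathcal L_{s_n}\cdots\mathcal L_{s_1}P\,d\mu_{s_n}$. Hence
$$\Big|\omega(\tilde U_t^*\tilde X\tilde U_t)-\sum_{j<n}\tilde D_j(\tilde X)\Big|\le C_nN^C(\alpha R^{11})^n\le C_nN^{C-\varepsilon n/2},\tag{9}$$
with $C$ independent of $n$. The same bound holds at earlier times.

**Removing the cutoff.** Apply (9) to $X'=L^{-3}\sum_{R/2<|p|\le R}a_p^*a_p$. Every $\tilde D_j(X')$ is negligible, because by Lemma 5 it consists of matrix elements between $R/2$-local vectors. Since $n$ is arbitrary, $\omega(\tilde U_s^*X'\tilde U_s)$ is negligible.

The modes above $R$ are untouched by $\tilde U_s$. Thus $\tilde U_s\psi_0$ is $R/2$-local, uniformly in $s\le t$. By Lemma 5, the right side of
$$\|(U_t-\tilde U_t)\psi_0\|\le\int_0^t\|(V(s)-\tilde V(s))\tilde U_s\psi_0\|\,ds$$
is negligible. Both evolved vectors are tame, so $\langle X\rangle_t-\omega(\tilde U_t^*\tilde X\tilde U_t)$ is negligible too.

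Together with Lemma 5(3) and (9), this proves that for every $k$ and all sufficiently large $n$,
$$\langle X\rangle_t=\sum_{j<n}D_j(X)+O(N^{-k}).\tag{10}$$

Finally, $D_j(X)$ does not depend on $\theta$. Taking $\theta$ small in (6) and using Lemma 5(3) gives $|D_j(X)|\le CN^\eta\alpha^j$ for each $j$ and $\eta$. Inserting this into (10) proves Theorem 1. ∎

## 6. Proof of Theorem 2

### 6.1 The leading term

By (10), up to an arbitrarily high power of $1/N$, the difference $F_t[J]-F_0[J]$ is a finite sum of the terms
$$\mathcal F_n=D_n(X_F)-J(0)\sum_{j=0}^n\overline{D_j(X_\Psi)}\,D_{n-j}(X_\Psi),\qquad n\ge1.$$
Since $\rho_0$ commutes with $X_F$, we have $\omega([O,X_F])=0$ for every polynomial $O$. Also $D_0(X_\Psi)=0$. Hence $\mathcal F_1=0$.

By the Jacobi identity, $\omega([H_3(s_2),[H_3(s_1),X_F]])$ is symmetric in $s_1,s_2$. The part of $D_2(X_F)$ with two cubic vertices is therefore
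$$-\tfrac12\,\omega\big([B+B_1,[B+B_1,X_F]]\big).$$
Commutation with $X_F$ preserves Wick degree, so the mixed terms vanish. The $B_1$ term equals
$$L^{-3}J(0)\,|[B_1,c_0]|^2=J(0)\,|D_1(X_\Psi)|^2,$$
and it cancels in $\mathcal F_2$.

Each Wick monomial $O$ of $B$ satisfies $[O,X_F]=L^{-3}\Delta\,O$. For the two displayed types of monomial, $\Delta=J_1+J_2-J_3$ and $\Delta=J_1+J_2+J_{-3}$. The contractions of $[O,O^*]$ give $\mathcal C(f)$ and $\mathcal C'(f)$, and there are two and six pairings respectively. So the $B$ term equals (3).

By parity, the number of cubic vertices is even. Every remaining term therefore has $n=n_4=2$, or $n=3$ and $n_4\ge1$, or $n\ge4$. In each case
$$\alpha^n(\chi/\sqrt N)^{n_4}\le C\alpha^2(\alpha^2+\chi^2/N).$$
Using (6) with $\theta$ small proves the bound with $\Theta=1$. The same count proves the statement for $X_G$.

### 6.2 The gain from oscillations

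Let $\hat v(0)=0$. Then $(\Omega-E)/\lambda$ is bounded in Schwartz space, so $\frac12\le D^2\Omega\le2$ for $\lambda\le\lambda_0$. We work with the cut-off terms and expand all vertices in $b,b^*$. We need three observations.

- Vertex $j\ge1$ depends on time only through $e^{is_j\Phi_j}$, where $\Phi_j=\sum\sigma\,\Omega(p)$ is summed over its legs $(p,\sigma)$.
- A contraction of two legs of equal sign is $O(\kappa)$. We call such an edge *anomalous*.
- The monomials of $X_F$ with two legs of equal sign carry a factor $O(\kappa)$.

Suppose the two legs of vertex $0$ do not lie on a common cycle. Then the graph splits into one part attached to $c_0^*$ and one attached to $c_0$. The factors (5) split in the same way. Summing over the interleavings of the two sets of times turns the simplex integral into a product of two simplex integrals. These graphs therefore sum exactly to the subtracted term in $\mathcal F_n$.

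It remains to improve (6) for graphs with a cycle through vertex $0$. Here a cycle is simple, and loops count as cycles.

**Case 1: some cycle uses two legs of equal sign at a vertex $j\ge1$.** Integrate over $s_j$ first. This gains a factor
$$\mathfrak m=\min\big(1,\,2/(t|\Phi_j|)\big).$$
Take a flow bounded by $2R$, and add momentum $k\in\Lambda_R^*$ around the cycle. The phase becomes
$$\phi(k)=\pm\big(\Omega(p+k)+\Omega(p'-k)\big)+\text{const}.$$
This function is uniformly convex or concave, with critical point $(p'-p)/2$. In polar coordinates about that point, $|\partial_r\phi|\ge r$. Hence the set $\{|k|\le CR:\ |\phi(k)|\le h\}$ has volume at most $CRh$.

On a lattice cell, $\phi$ varies by at most $CR/L$. So the fraction of $k\in\Lambda_R^*$ with $|\phi(k)|\le h$ is at most $C(h+1/L)$. A dyadic decomposition shows that the average of $\mathfrak m$ over $k\in\Lambda_R^*$ is at most
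$$C\big(t^{-1}\log(2t)+L^{-1}\big).\tag{11}$$
For each $k$, every flow bounded by $R$ is the shift by $k$ of a flow bounded by $2R$. Averaging over $k$ and using (4), we gain the factor (11) in (6).

**Case 2: there is no such cycle.** Let $\mathcal Z$ be a cycle through vertex $0$, and let $j\ge1$ lie on it. The two legs of $j$ on $\mathcal Z$ have opposite signs.

No third leg of $j$ is connected to $\mathcal Z\setminus\{j\}$ by a path avoiding $j$. Otherwise any two of these three legs would lie on a cycle, and two of them have equal sign.

The other legs of $j$ thus form loops, or lead to components separated from vertex $0$ by $j$. Their total momentum is zero. So the two legs on $\mathcal Z$ are $b_p$ and $b_p^*$, with the same $p$. Moreover, all vertices in those components have index greater than $j$. Indeed, the least vertex of such a component needs a neighbor of smaller index, and that neighbor can only be $j$.

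Now take $j$ maximal on $\mathcal Z$. Then $E_j$ consists exactly of its two edges on $\mathcal Z$. If neither is anomalous, the factor (5) is
$$\omega(b_p^*b_p)\,\omega(b_pb_p^*)-\omega(b_pb_p^*)\,\omega(b_p^*b_p)=0 .$$
So a contributing graph has an anomalous edge on $\mathcal Z$.

Sum the signs of the legs on $\mathcal Z$, once by edges and once by vertices. This shows that either a second edge is anomalous, or the two legs of vertex $0$ have equal sign. In both cases we gain $\kappa^2$ in (6).

The logarithm in (11) and the powers of $R$ are absorbed into $N^\eta$ by taking $\theta$ small. ∎

## 7. Proof of Theorem 3

For $\sigma\in\{\pm\}^3$, put
$$\Phi_\sigma=\sigma_1\Omega_1+\sigma_2\Omega_2+\sigma_3\Omega_3,\qquad e_\sigma=\int_0^te^{is\Phi_\sigma}\,ds.$$

**Lemma 8.** *Under the assumptions of Theorem 3, uniformly for $S$ in a bounded subset of $\mathcal S(\mathbb R^6)$,*
$$\frac1{L^6}\sum_{p_1,p_2}S\,|e_\sigma|^2=\frac{2\pi t}{(2\pi)^6}\int\delta(\Phi_\sigma)\,S+O(1).$$
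*The integral is bounded. For fixed $S$ it is Lipschitz in $\lambda\in[0,\lambda_0]$. It vanishes if all three signs agree.*

*Proof.* At $\lambda=0$, the Hessian of $\Phi_\sigma$ is
$$\begin{pmatrix}\sigma_1+\sigma_3&\sigma_3\\\sigma_3&\sigma_2+\sigma_3\end{pmatrix}\otimes\mathrm{Id}_3.$$
The $2\times2$ determinant is $3$ or $-1$. For $\lambda\le\lambda_0$ it follows that $|\nabla\Phi_\sigma(x)|$ is comparable to $|x|$ on $\mathbb R^6$. All derivatives of order at least two are bounded.

Let $\mathcal I(\tau)=\int Se^{i\tau\Phi_\sigma}dx$. Cut off smoothly at $|x|\sim|\tau|^{-1/2}$ and integrate by parts outside this ball. This gives
$$|\mathcal I(\tau)|\le C(1+|\tau|)^{-3}.$$
The same argument gives $|\partial_\lambda\mathcal I(\tau)|\le C(1+|\tau|)^{-2}$.

Thus the image of $S\,dx$ under $\Phi_\sigma$ has a continuous density. Its value at zero is
$$\int\delta(\Phi_\sigma)\,S=\frac1{2\pi}\int_{\mathbb R}\mathcal I(\tau)\,d\tau .$$
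This value is bounded and Lipschitz in $\lambda$. If all signs agree, the density is supported in a half-line ending at zero, so the value is zero.

For $|\tau|\le t$, the derivatives of order $k$ of $Se^{i\tau\Phi_\sigma}$ have $L^1$ norm $O(t^k)$. Poisson summation gives, for every $k>6$,
$$L^{-6}\sum Se^{i\tau\Phi_\sigma}=(2\pi)^{-6}\,\mathcal I(\tau)+O\big((t/L)^k\big).$$
Take $k\ge2/\varepsilon$, and use $|e_\sigma|^2=\int_{-t}^t(t-|\tau|)e^{i\tau\Phi_\sigma}d\tau$. The claim follows from the decay of $\mathcal I$. ∎

Apply Theorem 2 with $\eta=\varepsilon$. Since $\alpha^2=g^2t^2$ and $L\ge t$, we obtain
$$F_t[J]-F_0[J]=\mathcal B_t[J]+O\big(g^2t\,N^{-\varepsilon}(1+\kappa^2t)\big).\tag{12}$$
In both parts of Theorem 3, $\kappa^2t$ is bounded. It remains to evaluate $\mathcal B_t$.

Note that $\mathcal C(f)=f_3+f_1f_3+f_2f_3-f_1f_2$. Each of these four terms becomes Schwartz on $\mathbb R^6$ after multiplication by a Schwartz function of $p_1$ or of $p_2$.

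**Part (b).** In $H_3$, substitute $a_p=u_pb_p-w_pb_{-p}^*$ and $a_k+a_{-k}^*=\gamma_k(b_k+b_{-k}^*)$. Collecting terms gives
$$\beta=\mathcal M\,e_{(-,-,+)},\qquad\beta'=\mathcal M'\,e_{(-,-,-)},\qquad\mathcal M'=-\sum_{\{i,j,k\}=\{1,2,3\}}\hat v_i\gamma_iw_ju_k .$$
Every term of $\mathcal M$ contains a Schwartz function of $p_1$ or $p_2$, and $\mathcal M'$ is Schwartz on $\mathbb R^6$. Lemma 8 therefore applies to both sums in (3). It gives $\mathcal B_t[J]=g^2t\,Q_\lambda[J]+O(g^2)$. Together with (12), this proves (b).

**Part (a), the distribution.** By (1), $a_p(s)-e^{-is\Omega}a_p$ is $\lambda$ times a combination of $e^{\pm is\Omega}a_p$ and $e^{\pm is\Omega}a_{-p}^*$. The coefficients are bounded in Schwartz space. Hence
$$\beta=(\hat v_1+\hat v_2)\,e_{(-,-,+)}+\lambda\sum_\sigma r_\sigma e_\sigma,\qquad\beta'=\lambda\sum_\sigma r'_\sigma e_\sigma .\tag{13}$$
In $a^*_{q+k}(s)\,(a_k+a^*_{-k})(s)\,a_q(s)$, an annihilation operator from either of the first two factors comes with a Schwartz function of its momentum, counting $\hat v(k)$. So every term of $r_\sigma$ contains a Schwartz function of $p_1$ or $p_2$, and $r_\sigma'$ is Schwartz on $\mathbb R^6$.

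For the terms containing $r_\sigma$, bound $|\mathcal C(f)|$ by $f_3+f_1f_3+f_2f_3+f_1f_2$. Cauchy–Schwarz and Lemma 8 then give, uniformly for $|J|\le1$,
$$\mathcal B_t[J]=\frac{g^2}{2L^6}\sum_{p_1,p_2}|e_{(+,+,-)}|^2(\hat v_1+\hat v_2)^2(J_1+J_2-J_3)\,\mathcal C(f)+O(\lambda g^2t).\tag{14}$$
They also give $|\mathcal B_t[J]|\le Cg^2t$.

For smooth $J$, Lemma 8 turns (14) into $g^2t\,(Q_0[J]+O(\lambda+1/t))$. Since $g^2t=T/N$ and $1/t=\lambda^2/T$, the first formula follows from (12).

**Part (a), the condensate.** Here $a_0(s)=a_0$. Therefore
$$\begin{aligned}D_1(X_\Psi)&=-\frac{ig}{L^3}\int_0^t\sum_k\hat v(k)\,\omega\big((a_k(s)+a^*_{-k}(s))\,a_{-k}(s)\big)\,ds\\&=-igt\Big(L^{-3}\sum_k\hat v(k)f(k)+O(\lambda)\Big).\end{aligned}$$
Replacing the sum by an integral costs $O(1/L)=O(\lambda^2)$. Theorem 1 with $n=2$ and $\eta=\varepsilon/2$ gives the formula for $\Psi_t$.

**Part (a), the closed equation.** We have
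$$\tfrac12|e_{(+,+,-)}|^2=\int_0^t\frac{\sin((t-s)\Phi)}\Phi\,ds .$$
So (12) and (14) give the closed equation with $f$ in place of $F_s$.

Let $\|h\|_1=L^{-3}\sum|h|$. We claim that $\|F_s-f\|_1\le CN^\varepsilon g^2t$ for all $s\le t$. For $s\ge1$, this follows from (12) at time $s$ and $|\mathcal B_s[J]|\le Cg^2s$, by taking the supremum over $|J|\le1$. For $s\le1$, it follows from Theorem 1 on $[0,1]$ and $D_1(X_F)=0$.

Use $|\sin((t-s)\Phi)/\Phi|\le t$ and the quadratic expression for $\mathcal C$. Replacing $f$ by $F_s$ changes the integral term by at most
$$Cg^2t^2\sup_{s\le t}\|F_s-f\|_1\le Cg^2t\,N^\varepsilon\alpha^2\le CN^{-1-\varepsilon}.$$
This completes the proof. ∎

## 8. Proof of Proposition 4

Here $\Lambda^*=\mathbb Z^3$. Choose $\hat v$ with $\hat v=E$ on $\{|p|\le2\}$. Let $k_1=(1,0,0)$ and $k_2=(0,1,0)$. Choose $f$ with $f(k_1)=0$ and $f(k_1+k_2)>0$, and let $J$ be the indicator of $\{k_1\}$.

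Since $f(k_1)=0$, every summand of (3) is nonnegative. On $\{|p|\le2\}$ we have $\Omega=\sqrt{1+2\lambda}\,E$, so $\Phi(k_1,k_2)=0$. The identity (13) holds for all $t$ and $L$. It gives $|\beta(k_1,k_2)|\ge(1-C\lambda)t$. Hence $\mathcal B_t[J]\ge c(gt)^2$.

On the other hand, $\hat v\ge0$ implies $H_4\ge-C\mathcal N/N$. In the initial state $W\rho_0W^*$, the energy is $\omega(H_2+H_3+H_4)=O(1)$ and the expected particle number is $O(N)$. Both are conserved, so the kinetic energy stays bounded for all time.

In particular, the occupations of the modes $\pm k_1$ stay bounded. The coefficients in (1) are bounded too, so $0\le F_t[J]\le C$ for all $t$. ∎
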